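\documentclass[10pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newenvironment{demon}[1]{{\flushleft \bf Proof #1: }}{\hfill $\square$ \vspace{5mm}}
\newenvironment{demo}{{\flushleft \bf Proof: }}{\hfill $\square$ \vspace{5mm}}

\newcommand{\R}{\mathbf R}
\newcommand{\M}{\widetilde{M}}
\newcommand{\X}{\widetilde{X}}
\newcommand{\Dis}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the polynomial equidistribution of products of horocycle flows in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Consider finitely many closed negatively curved surfaces, at most one of which has constant curvature. We move along their horocycles at unit speed, or at the speed prescribed by a Gibbs measure, and prove that the orbits of the product flow equidistribute with a polynomial error term. The only obstruction is a finite union of correspondences, which come from common finite covers of the surfaces. No pinching or Diophantine condition is needed. We apply this estimate to joinings, and we show that horocycle flows in variable curvature are polynomially mixing of all orders.
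\end{abstract}

\noindent
{\bf Primary AMS classification:} 37D40, 37A17, 37A25 \\
{\bf Secondary AMS classification:} 37D35, 37A35, 53C24

\section{Introduction and statement of results}

Let $M=\Gamma\backslash\M$ be a closed oriented surface with a smooth metric of negative curvature. We scale the metric so that the geodesic flow $(g_s)$ of $X=T^1M$ has topological entropy $1$. The strong unstable leaves of this flow are oriented curves, the {\em horocycles}. Bowen and Marcus \cite{BM} showed that their foliation is uniquely ergodic. Schapira \cite{Sch} extended this result to the quasi-invariant transverse measures attached to a H\"older potential $f$, and studied the equidistribution of the leaves towards the Gibbs measure of $f$.

\noindent
Her construction provides a measure $\mu^f_{H^+}$ on each leaf $H^+$. When $f$ is Lipschitz, we use a positive multiple $\ell$ of these measures as a clock: the point $h_tx$ lies on the horocycle of $x$, at signed $\ell$-distance $t$ from $x$. We call any flow obtained in this way a {\em horocycle flow}. It has a unique invariant probability measure. The geometric potential gives the usual {\em unit speed} flow. The zero potential gives the {\em Margulis flow} $(u_t)$, which satisfies
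\begin{equation}\label{comm}
g_s\circ u_t=u_{e^st}\circ g_s .
\end{equation}
All $C^2$ time changes of these two flows are also included.

\noindent
In constant curvature, unique ergodicity is only the beginning of the theory. Ratner classified the invariant measures of products of horocycle flows \cite{Ra83}, treated their smooth time changes \cite{Ra87}, and described the distribution of every orbit \cite{Ra91}. Polynomial error terms came thirty years later. They were obtained for arithmetic quotients by Lindenstrauss, Mohammadi and Wang for two factors \cite{LMW}, and by Lindenstrauss, Mohammadi and Yang for several factors \cite{LMY}. In variable curvature, Feldman and Ornstein \cite{FO} proved the rigidity of isomorphisms between Margulis flows, and Adam and Baladi \cite{AB} studied the rate of equidistribution of a single flow. We know of no rate for a product. The purpose of this paper is to establish one, for any number of factors.\\

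\noindent
{\bf Assumptions: }{\em The surfaces $M_1,\dots,M_k$ are as above, and at most one of them has constant curvature. Each $X_i=T^1M_i$ carries a horocycle flow $h^i$, with invariant probability $m_i$.}\\

\noindent
We write $h_t$ and $g_s$ for the diagonal flows on $Y=X_1\times\dots\times X_k$, and put $m=m_1\times\dots\times m_k$. Let $\|\Phi\|$ be the sum of the supremum norm and of the Lipschitz constant of a function $\Phi$. The quantity to be estimated is the {\em discrepancy}
$$
\Dis_T(z)=\sup_{\|\Phi\|\le1}\left|\frac1T\int_0^T\Phi(h_tz)\,dt-\int_Y\Phi\,dm\right|,\qquad z=(x_1,\dots,x_k)\in Y.
$$
There is one visible obstruction to its decay. Let $u^i$ be the Margulis flow of $M_i$ having the same mean speed as $h^i$. If $\iota:\M_i\to\M_j$ is an orientation preserving isometry, there is a unique real number $s$ such that $\psi=g_s\circ d\iota$ conjugates $u^i$ to $u^j$. We call $\psi$ a {\em sheet}, and denote by $Z_{ij}\subset X_i\times X_j$ the projection of the union of the graphs of all the sheets. We shall see that $Z_{ij}$ is a finite cover of both factors when $M_i$ and $M_j$ have a common finite Riemannian cover, and is empty otherwise. Put
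$$
d_T(z)=\min_{i<j}\ \min\Bigl(1,\ d\bigl(g_{-\log T}(x_i,x_j),Z_{ij}\bigr)\Bigr),
$$
with $d_T=1$ if all the $Z_{ij}$ are empty. Our main result says that there is no other obstruction.

\begin{theo}\label{main}
There are constants $C,\kappa>0$ such that, for every $z\in Y$ and every $T\ge1$,
$$
\Dis_T(z)\le \frac{C\,T^{-\kappa}}{d_T(z)}.
$$
In particular, if no two of the surfaces have a common finite Riemannian cover, the product flow is uniquely ergodic, and all its orbits equidistribute at the same polynomial rate.
\end{theo}

\noindent
The theorem also applies to one surface and several speeds. Let $M$ have variable curvature, and let $c_1,\dots,c_k$ be distinct positive numbers, such that no $|\log(c_i/c_j)|$ is the translation length of an isometry of $\M$. For the flows $(h_{c_it})$, the sheets are the maps $g_{\log(c_j/c_i)}\circ d\iota$, so the diagonal does not meet $Z_{ij}$. Since the diagonal is compact and $g$-invariant, we get for Lipschitz functions, {\em uniformly in} $x$,
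$$
\frac1T\int_0^T\varphi_1(h_{c_1t}x)\cdots\varphi_k(h_{c_kt}x)\,dt=\prod_i\int_X\varphi_i\,dm+O(T^{-\kappa}).
$$

\noindent
For Margulis flows, we can also treat the points which are very close to the exceptional set. An orbit is well distributed as soon as it has drifted far from this set in the horocyclic direction.

\begin{theo}\label{sharp}
Assume that $h^i=u^i$ for all $i$. There are $C,\kappa>0$ such that, for every $z\in Y$ and $1\le R\le T$, one of the following holds:
\begin{enumerate}
\item $\Dis_T(z)\le CR^{-\kappa}$;
\item there are $i<j$, a point $y$ with $(x_i,y)\in Z_{ij}$, and a function $a:[0,T]\to[-R,R]$, such that $d(u_ty,u_{t+a(t)}x_j)\le R/T$ for all $t\in[0,T]$.
\end{enumerate}
\end{theo}

\noindent
Letting $T\to\infty$ with $R$ fixed, we see that the orbit of $z$ equidistributes towards $m$, unless $(x_i,u_ax_j)\in Z_{ij}$ for some $i<j$ and some $a\in\R$. For general parametrizations, Theorem \ref{main} gives the following description of the joinings.

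\begin{theo}\label{joinings}
Let $\rho$ be an ergodic invariant probability of the product flow. There is a partition of $\{1,\dots,k\}$ into blocks, such that $\rho$ is the product of its marginals on the blocks. For each block $b$, with least element $i$, there are a closed surface $N$, finite Riemannian coverings $\pi_j:N\to M_j$, numbers $s_j$ and measurable functions $a_j:T^1N\to\R$, for $j\in b$, with the following property. The marginal of $\rho$ on $b$ is the image of the invariant probability of the lift of $h^i$ to $T^1N$ under the map
$$v\mapsto\bigl(h^j_{a_j(v)}\,g_{s_j}\,d\pi_j(v)\bigr)_{j\in b}.$$
\end{theo}

\noindent
Our second application concerns multiple mixing. For the classical horocycle flow, this property is due to Marcus \cite{Ma78}. Quantitative versions were proved in \cite{BEG} for homogeneous flows, and in \cite{KR} for three-fold mixing of smooth time changes in constant curvature.

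\begin{theo}\label{mixing}
Let $h$ be a horocycle flow on a surface of variable curvature, and let $k\ge2$. There are $C,\kappa>0$ such that, for all distinct $t_1,\dots,t_k$ and all $\varphi_i$ with $\|\varphi_i\|\le1$,
$$
\left|\int_X\prod_{i=1}^k\varphi_i\circ h_{t_i}\,dm-\prod_{i=1}^k\int_X\varphi_i\,dm\right|\le C\,\Bigl(\min_{i\ne j}|t_i-t_j|\Bigr)^{-\kappa}.
$$
\end{theo}

\noindent
We do not compute $C$ and $\kappa$, which come in part from compactness arguments.\\

\noindent
Let us describe the proof. Two nearby horocycles slide along each other, and in constant curvature this shear is governed by a polynomial. In general it is governed by a second measure of \cite{Sch}, the measure $\overline\mu^f_{H^+}$ of the Liouville potential, read in the Margulis parameter. We call it the {\em profile} of the horocycle. In variable curvature, the profile is so irregular that it determines the horocycle up to isometry. Hence two factors cannot shear in the same nonlinear way, except near $Z_{ij}$. On the other hand, polynomial mixing shows that a correlation between the factors survives very few relative time shifts. Together these facts force a badly distributed orbit to concentrate, scale after scale, more than its first coordinate is able to.

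\noindent
Several ingredients are borrowed. The use of shearing is due to Ratner, and to Feldman and Ornstein in variable curvature. Disjointness is derived from unequal shears in \cite{KLU}, and the shape of the temporal distance is used as an invariant by Tsujii and Zhang \cite{TZ}. The almost orthogonality argument is in the spirit of Venkatesh \cite{Ve}. We control the visits to the exceptional set with a Margulis function, as in \cite{EMM} and \cite{LMW}.\\

\noindent
Section \ref{prelim} sets up the notations and compares two nearby horocycles. Section \ref{profiles} studies the profiles and the exceptional set. Theorems \ref{main} and \ref{sharp} are proved in section \ref{means}, and Theorems \ref{joinings} and \ref{mixing} in section \ref{appl}.

\section{Notations, preliminaries}\label{prelim}

The letters $C$ and $A$ denote large constants, and $c$ and $\alpha$ small positive ones. They depend only on the flows under consideration, and may change from line to line. Lebesgue measure on $\R$ is denoted by $|\cdot|$.

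\subsection{Geometry}

Let $\X=T^1\M$, endowed with the Sasaki distance $d$. A vector $x\in\X$ has endpoints $x^\pm\in\partial\M$ and horocycle $H^+(x)$. If $x^+=y^+$, there is a unique number $\Delta$ such that $y$ lies on the strong stable leaf of $g_\Delta x$. For a Lipschitz function $F$ on $X$, put
$$
\beta^F(x,y)=\lim_{s\to+\infty}\left(\int_0^{s+\Delta}F(g_rx)\,dr-\int_0^sF(g_ry)\,dr\right).
$$
Stable leaves contract exponentially. So, if $d^{ss}$ is the distance along them,
\begin{equation}\label{beta}
\beta^F(x,y)=\int_0^\Delta F(g_rx)\,dr+O\bigl(d^{ss}(g_\Delta x,y)\bigr).
\end{equation}
We shall use three theorems on closed negatively curved surfaces.
\begin{itemize}
\item (Dolgopyat \cite{Do}) The geodesic flow mixes H\"older functions at an exponential rate, for the measure of maximal entropy.
\item (Katok \cite{Ka}) If the Liouville measure has maximal entropy, then the curvature is constant.
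\item (Otal \cite{Ot}, Croke \cite{Cr}) An isomorphism between the fundamental groups of two such surfaces which preserves translation lengths is induced by an isometry of the universal covers.
\end{itemize}

\subsection{Measures and flows associated to a potential}

We refer to \cite{Sch}, \cite{PPS} and \cite{Ma77} for the facts recalled here. Let $f$ be Lipschitz, with pressure $\delta^f$, and let $F=\delta^f-f$. The measures $\ell$ on the horocycles form a $\Gamma$-invariant family. They have full support and no atoms. The map between two horocycles which preserves forward endpoints has Jacobian $\exp\beta^F(x,y)$ at a point $x$ with image $y$. Arc length corresponds to the geodesic curvature $F$ of the horocycles, which is a $C^1$ function \cite{HP}. The Margulis length corresponds to $F=1$. Up to a constant factor, it depends only on the Riemannian manifold $\M$ \cite{Ha}, and this justifies the definition of the sheets.

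\noindent
Let $\mu^0$ be the invariant transverse measure. The invariant probability $m$ of $h$ is locally $\ell\times\mu^0$; this normalizes $\mu^0$. We then normalize the Margulis length so that its product $m^0$ with $\mu^0$ is a probability. This is the measure of maximal entropy. The flow $u$ is minimal. We define $w$ by $h_tx=u_{w(x,t)}x$.

\noindent
An arc of a horocycle of small Riemannian length $\eps$ has measure between $c\eps^A$ and $C\eps^\alpha$, for $\ell$ as well as for the Margulis length. The holonomies and their Jacobians are H\"older. It follows that $u_tx$, $h_tx$, $w(x,t)$ and the inverse of $w(x,\cdot)$ are H\"older functions of $(x,t)$, for bounded $t$.

\noindent
The Liouville measure induces a current on the space of geodesics, of the form
$$d\mathcal L(\xi,\xi')=\mathcal G(\xi,\xi')\,d\nu(\xi)\,d\nu(\xi').$$
Here $\nu$ is a visual measure, and $\mathcal G$ is positive and continuous off the diagonal. The map $\xi_x(t)=(u_tx)^+$ is a homeomorphism from $\R$ onto $\partial\M\setminus\{x^-\}$. Pull back the measure $\mathcal G(x^-,\cdot)\,\nu$ by $\xi_x$. The {\em profile} $\lambda_x$ is the distribution function of the resulting measure, normalized by $\lambda_x(0)=0$ and $\lambda_x(1)=1$. It is a strictly increasing function on $\R$, it depends only on the image of $x$ in $X$, and $\lambda_x(t)$ is continuous in $(x,t)$. Up to positive factors independent of $t$,
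\begin{equation}\label{cov}
\lambda_{u_ax}(t)\ \propto\ \lambda_x(a+t)-\lambda_x(a),\qquad \lambda_{g_sx}(e^st)\ \propto\ \lambda_x(t).
\end{equation}

\subsection{Comparison of two horocycles}

Let $x,x'\in\X$. When $\xi_x(t)\ne x'^-$, we define $\tau(t)$ and $\Delta(t)$ by requiring that $u_{\tau(t)}x'$ lie on the strong stable leaf of $g_{\Delta(t)}u_tx$. We put $S(t)=\tau(t)-t$, and we have $\tau'=e^\Delta$. Similarly, $\theta(t)$ is defined by $(h_{\theta(t)}x')^+=(h_tx)^+$. For three vectors,
\begin{equation}\label{cocycle}
\Delta_{x,x''}=\Delta_{x,x'}+\Delta_{x',x''}\circ\tau_{x,x'},\qquad \theta_{x,x''}=\theta_{x',x''}\circ\theta_{x,x'}.
\end{equation}
By (\ref{comm}), the functions $\Delta$ and $S$ of the pair $g_{-\log L}u_t(x,x')$ are
\begin{equation}\label{scale}
r\mapsto\Delta(t+Lr)\qquad\mbox{and}\qquad r\mapsto S(t+Lr)/L.
\end{equation}
The increments of $\Delta$ are cross ratios. Otal's formula \cite{Ot} states that $\Delta$ is {\em monotone} on each interval $I$ where it is defined, and that, with a suitable normalization of $\mathcal L$, its oscillation on $I$ is
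$$
\omega(I)=\mathcal L\bigl(\mathcal A\times\xi_x(I)\bigr).
$$
Here $\mathcal A$ is the arc from $x^-$ to $x'^-$ which avoids $\xi_x(I)$. Finally, we put
$$\varrho(x,x')=|S(0)|+\sup_{[0,1]}|\Delta|,$$
and $\varrho=\infty$ if $\Delta$ is not defined on all of $[0,1]$.

\begin{lem}\label{shape}
There is $\delta_0>0$ such that the following holds whenever $\omega(I)\le\delta_0$.
\begin{enumerate}
\item[(a)] If $J\subset I$, then $\omega(J)\ge c\,(|J|/|I|)^A\,\omega(I)$. For $K\ge1$, the function $\Delta$ is defined on the concentric interval $KI$, and $\omega(KI)\le CK^A\omega(I)$, provided this bound is at most $\delta_0$.
\item[(b)] If $I=[0,1]$, then $\Delta=\Delta(0)\pm\omega(I)\,(\lambda_x+o(1))$ on $I$, uniformly as $\omega(I)\to0$.
\item[(c)] If $I=[t,t+1]$ and $|\Delta(t)|\le1$, then $d^{ss}(g_{\Delta(t)}u_tx,u_{\tau(t)}x')\le C\omega(I)$.
\end{enumerate}
Moreover, $c\,d(x,x')^A\le\varrho(x,x')\le C\,d(x,x')^\alpha$ when $d(x,x')$ or $\varrho(x,x')$ is small.
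\end{lem}

\begin{demo}
By (\ref{scale}) and $\Gamma$-invariance, we may assume that $I=[0,1]$ and that $x$ lies in a fixed compact set. Then $\omega(I)$ is small if and only if $\mathcal A$ is short. In this case, uniformly for intervals $J\subset[-1,2]$,
$$
\omega(J)=(1+o(1))\,\nu(\mathcal A)\int_{\xi_x(J)}\mathcal G(x^-,\cdot)\,d\nu .
$$
This gives (b). It also gives (c), because arc length on a stable horocycle has a positive continuous density with respect to $\nu$. By compactness, $\omega(3I)\le C\omega(I)$, and $\omega(J)\ge c\,\omega(I)$ if $J\subset I$ and $|J|\ge|I|/3$. Iterating these two bounds gives (a). The last assertion follows from (c) and the H\"older properties above.
\end{demo}

\noindent
The next lemma shows that the sublevel sets of $S$ behave like those of a polynomial.

\begin{lem}\label{good}
If $0<\varrho=\varrho(x,x')\le\delta_0/2$, then $|\{t\in[0,1]:|S(t)|\le\eps\varrho\}|\le C\eps^\alpha$ for all $\eps>0$. In particular $c\varrho\le\sup_{[0,1]}|S|\le2\varrho$.
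\end{lem}

\begin{demo}
We may assume that $\eps$ is small. Recall that $S'=e^\Delta-1$. If $\sup|\Delta|\le\varrho/10$, then $|S|\ge\varrho/2$ everywhere. Otherwise, consider the interval $J$ where $|\Delta|\le\sqrt\eps\,\varrho$. If it is not empty, then $\omega([0,1])\ge\varrho/20$ and $\omega(J)\le2\sqrt\eps\,\varrho$. So $|J|\le C\eps^{1/2A}$ by Lemma \ref{shape}(a). The complement of $J$ consists of at most two intervals, on each of which $|S'|\ge\sqrt\eps\,\varrho/2$. They contribute at most $8\sqrt\eps$.
\end{demo}

\subsection{Means on a single surface}

An $\alpha$-H\"older function of norm $1$ is within $O(\eps^\alpha)$ of a function of Lipschitz norm $O(\eps^{\alpha-1})$. Hence a discrepancy $\Dis$ for Lipschitz functions gives a discrepancy $O(\Dis^\alpha)$ for $\alpha$-H\"older ones. The following lemma combines Dolgopyat's theorem with classical arguments of Margulis and Marcus (see \cite{Ma77}, \cite{FU}).

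\begin{lem}\label{single}
There is $\eta\in(0,1)$ such that, for $\|\varphi\|,\|\varphi'\|\le1$, $x\in X$, $T\ge1$ and $a\neq0$,
$$
\left|\frac1T\int_0^T\varphi(h_tx)\,dt-m(\varphi)\right|\le CT^{-\eta},\qquad |w(x,a)-a|\le C(1+|a|)^{1-\eta},
$$
$$
\left|\int_X(\varphi\circ h_a)\,\varphi'\,dm-m(\varphi)\,m(\varphi')\right|\le C|a|^{-\eta}.
$$
Moreover $m(F)=1$.
\end{lem}

\begin{demo}
Consider first the flow $u$. Its mean on $[0,T]$ is the mean of $\varphi\circ g_{\log T}$ on the arc $u_{[0,1]}y$, where $y=g_{-\log T}x$. Move this arc by holonomy along the $\eps$-ball of the weak stable leaf of $y$. We obtain a box, on which the $m^0$-mean of $\varphi\circ g_{\log T}$ differs from the mean on the arc by $O(\eps^\alpha)$. The Margulis coordinates are bi-H\"older. So the normalized indicator function of the box is within $\eps$, in $L^1(m^0)$, of a function of norm $O(\eps^{-A})$. By Dolgopyat's theorem the total error is $O(\eps^\alpha+\eps^{-A}T^{-c})$, and we take for $\eps$ a small negative power of $T$.

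\noindent
Next, the function $\bar\varphi(x)=\int_{u_{[0,1]}x}\varphi\,d\ell$ is H\"older, and $m^0(\bar\varphi)=m(\varphi)$. We have
$$\int_0^T\varphi(h_tx)\,dt=\int_0^{w(x,T)}\bar\varphi(u_rx)\,dr+O(1).$$
Taking $\varphi=1$ gives the estimate for $w$, and the estimate for a general $\varphi$ follows.

\noindent
Put $J_s=\exp\int_0^sF\circ g_r\,dr$. The map $g_s$ has Jacobian $J_s$ for $\ell$, and multiplies $\mu^0$ by $e^{-s}$. So its Jacobian for $m$ is $e^{-s}J_s$. In particular $m(J_s)=e^s$, and $m(F)=1$. Suppose now that $m(\varphi)=0$ and that $|a|$ is large, and let $\eps=|a|^{-1/2}$. Then
$$
\int(\varphi\circ h_a)\,\varphi'\,dm=\int\left(\frac1\eps\int_0^\eps\varphi(h_ag_sx)\,ds\right)\varphi'(x)\,dm(x)+O(\eps).
$$
We have $h_ag_sx=g_sh_{v(s)}x$, where $\int_0^{v(s)}J_s(h_rx)\,dr=a$. Differentiate this relation, and apply the first estimate to $F$. We find $v'(s)=-a\,(1+O(\eps+|a|^{-\eta}))$. Up to $O(\eps+|a|^{-\eta})$, the inner mean is therefore a mean of $\varphi$ on an orbit segment of length comparable to $|a|^{1/2}$. The first estimate concludes the proof, after decreasing $\eta$.
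\end{demo}

\noindent
The exponent $\eta$ is now fixed, and is taken to be the same for all the flows. To first order, the shear does not depend on the parametrization:

\begin{lem}\label{shear}
Let $L$ be large, and assume that $|\Delta|\le\delta\le\delta_0/2$ on $[-2L,2L]$. Then, for $|t|\le L$, we have $d(h_tx,h_{\theta(t)}x')\le C\delta$, $\theta'(t)=1+O(\delta)$, and
\begin{equation}\label{theta}
\theta(t)=\theta(0)+t+\int_0^t\Delta+O\bigl(\delta L^{1-\eta}+\delta^2L\bigr).
\end{equation}
Moreover, for all $x,x'\in X$ and $a\in\R$,
\begin{equation}\label{growth}
d(h_ax,h_ax')\le C(1+|a|)^A\,d(x,x')^\alpha .
\end{equation}
\end{lem}

\begin{demo}
Write $w=w(x,t)$, so that $|w|\le2L-1$. The first bound is Lemma \ref{shape}(c). The same lemma and (\ref{beta}) give
$$
\theta'(t)=1+\Delta(w)\,F(h_tx)+O\bigl(\delta^2+\omega([w,w+1])\bigr).
$$
Since $\Delta$ is monotone, the integral of $\omega([w,w+1])$ over $|t|\le L$ is $O(\delta)$. By Lemma \ref{single}, the function $t\mapsto\int_0^tF(h_rx)\,dr-w(x,t)$ is $O(L^{1-\eta})$. The total variation of $\Delta$ is at most $2\delta$, so an integration by parts yields
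$$
\int_0^t\Delta(w(x,r))\,F(h_rx)\,dr=\int_0^{w}\Delta+O(\delta L^{1-\eta})=\int_0^t\Delta+O(\delta L^{1-\eta}).
$$
This is (\ref{theta}). For (\ref{growth}), we may assume that the right side is small. By Lemma \ref{shape}, the first part then applies with $L=C(1+|a|)$ and $\delta=CL^Ad(x,x')^\alpha$. It remains to use $|\theta(a)-a|\le|\theta(0)|+C\delta|a|$ and the H\"older continuity of $h$ in time.
\end{demo}

\section{Profiles of horocycles, the exceptional set}\label{profiles}

In this section we consider two surfaces $M_1$ and $M_2$, not both of constant curvature, and we write $Z=Z_{12}$.

\subsection{The profile determines the horocycle}

\begin{prop}\label{rigid}
For $(x,y)\in X_1\times X_2$, the following conditions are equivalent:
$$\mbox{(i) }(x,y)\in Z;\qquad\mbox{(ii) }\lambda_x=\lambda_y;\qquad\mbox{(iii) }\lambda_x=\lambda_y\mbox{ on }[0,1].$$
If $Z$ is not empty, it is a finite cover of $X_1$ and of $X_2$. There is $\eps_0>0$ such that $d(\psi x,\psi'x)\ge\eps_0$ for any two distinct sheets and any $x\in\X_1$.
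\end{prop}

\begin{demo}
{\bf 1-} {\em If $\lambda_x=\lambda_{u_ax}$ for some $x$ and some $a\ne0$, the curvature is constant.} By (\ref{cov}), the set of such $x$ is closed and $u$-invariant, hence equal to $X$. Applying the geodesic flow, we get the same equality for all $x$ and all $a$. So every translation multiplies the measure $d\lambda_x$ by a constant, and $d\lambda_x$ is proportional to $e^{b(x)t}dt$. The function $b$ is continuous, and $b(g_sx)=e^{-s}b(x)$, so $b=0$. Thus the visual measure is equivalent to the Patterson measure. The Liouville measure and $m^0$ are then equivalent, and they are equal by ergodicity. Katok's theorem applies.

\noindent
Conversely, in constant curvature the profile does not depend on the vector, and the same argument shows that it is the identity. By what precedes, this profile never occurs in variable curvature.\\

\noindent
{\bf 2-} {\em In variable curvature, there is $\eps_0>0$ such that $\lambda_x=\lambda_{x'}$ and $d(x,x')<\eps_0$ imply $x=x'$.} Otherwise, take $x_n\ne x_n'$ in $\X$ with the same profile and $d(x_n,x_n')\to0$. By the first step they lie on distinct horocycles, so that $\Delta_n$ does not vanish identically on any interval. If the domain of $\Delta_n$ has a finite endpoint, $\Delta_n$ is unbounded there. Hence, given $K>0$, we can choose $T_n$ with $T_n\sup_{[0,T_n]}|\Delta_n|=K$, and we have $T_n\to\infty$.

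\noindent
If $K$ is large enough, Lemma \ref{good} and (\ref{scale}) provide $t_n\in[0,T_n]$ with $S_n(t_n)=\pm1$. By Lemma \ref{shape}, $d(u_{t_n}x_n,u_{t_n\pm1}x_n')\to0$. But $u_{t_n}x_n$ and $u_{t_n}x'_n$ have the same profile. A limit point $y$ of $u_{t_n}x_n$ in $X$ thus satisfies $\lambda_y=\lambda_{u_{\mp1}y}$, against the first step.\\

\noindent
{\bf 3-} {\em Conditions (i) and (ii) are equivalent.} Let $Z'$ be the set defined by (ii). It is compact, and invariant under the diagonal flows $g$ and $u$. It contains $Z$, since isometries preserve the Liouville current. Assume that it is not empty. Then both curvatures are variable, and the fibers of $Z'\to X_1$ are $\eps_0$-separated. Their cardinality is bounded, upper semicontinuous and $u$-invariant, hence constant by minimality. So $Z'\to X_1$ is a finite covering, and so is $Z'\to X_2$.

\noindent
Let $\mathcal N$ be a component of $Z'$. The images of $\pi_1(\mathcal N)$ in $\Gamma_1$ and $\Gamma_2$ are subgroups $\Gamma_1'$ and $\Gamma_2'$ of finite index. Both are identified with the quotient of $\pi_1(\mathcal N)$ by its center. The resulting isomorphism $\Gamma_1'\to\Gamma_2'$ preserves translation lengths. Indeed, a multiple of each closed geodesic lifts to a periodic orbit in $\mathcal N$, which projects to a closed geodesic of the same length in the other factor. By the theorem of Otal and Croke, this isomorphism comes from an isometry $\iota:\M_1\to\M_2$.

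\noindent
The cover of $\mathcal N$ associated to the center maps equivariantly to $\X_1\times\X_2$, and $\Gamma_1'$ acts cocompactly on it. So $d(y,d\iota(x))$ is bounded on its image. This image is $g$-invariant, whence $y=g_s\,d\iota(x)$ for some $s=s(x,y)$. It is also $u$-invariant. As $g_s\circ d\iota$ sends $H^+(x)$ onto $H^+(y)$, we get $u_ty=g_s\,d\iota(u_tx)$ for all $t$. Thus $\iota$ preserves the orientation, $g_s\circ d\iota$ is a sheet, and $Z'=Z$.

\noindent
Two distinct sheets take distinct values at every $x$, and these values have the same profile. The second step gives their separation.\\

\noindent
{\bf 4-} {\em Condition (iii) implies (i).} For $t\in[1/3,2/3]$, the two components of $g_su_t(x,y)$ have the same profile on $[-e^s/3,e^s/3]$, as soon as $e^s\ge3$. By compactness, these points tend to $Z'=Z$ as $s\to+\infty$, uniformly in $t$. In particular $Z$ is not empty. Lift $x$ and $y$. For large $s$, the sheets being separated, the whole curve $t\mapsto g_su_t(x,y)$ stays close to the graph of a single sheet $\psi_s$. By (\ref{scale}), the functions $S$ and $\Delta$ of the pair $(\psi_sx,y)$ tend to $0$ uniformly on $[1/3,2/3]$. Lemma \ref{shape} gives $d(u_{1/2}\psi_sx,u_{1/2}y)\to0$. Since $Z$ is closed and $u$-invariant, it contains $(x,y)$.
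\end{demo}

\subsection{Time spent near the exceptional set}

Choose $\delta_1\in(0,\delta_0/2)$ so small that $\varrho(\psi x,y)\le\delta_1$ holds for at most one sheet $\psi$. For $z=(x,y)$, put
$$
\sigma(z)=\min\Bigl(\delta_1,\ \inf_\psi\varrho(\psi x,y)\Bigr),\qquad
V_L(z)=\max\bigl(\sigma(g_{-\log L}z),\,L^{-\eta/2}\bigr)^{-\beta}\quad(L\ge1).
$$
These are functions on $X_1\times X_2$. The exponent $\beta\in(0,1)$ is chosen smaller than the exponent $\alpha$ of Lemma \ref{good}. Under the hypothesis of that lemma, we then have
\begin{equation}\label{moment}
\int_0^1|S|^{-\beta}\le C\varrho^{-\beta}.
\end{equation}
If $Z$ is empty, $V_L$ is bounded. Otherwise, Lemma \ref{shape} gives
\begin{equation}\label{sigma}
c\,d(z,Z)^A\le\sigma(z)\le C\,d(z,Z)^\alpha.
\end{equation}

\begin{lem}\label{drift}
For every large integer $q$, there are $b\ge1$ and $L_*$ such that, for $L\ge L_*$ and all $z$,
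$$
\frac1q\sum_{n=0}^{q-1}V_{L/q}(h_{nL/q}z)\le\frac12V_L(z)+b.
$$
The same inequality holds with $u$ in place of $h$.
\end{lem}

\begin{demo}
We may assume that $Z$ is not empty. Let $\hat z=(\hat x,\hat y)=g_{-\log L}z$ and $\sigma=\sigma(\hat z)$. If $\sigma\le L^{-\eta/2}$, each term on the left is at most $q^{-\eta\beta/2}V_L(z)$, which is enough for large $q$. Assume then that $\sigma>L^{-\eta/2}$. By Lemma \ref{single},
$$
z_n:=g_{-\log(L/q)}h_{nL/q}z=\bigl(g_{\log q}u_{n/q+e}\,\hat x,\ g_{\log q}u_{n/q+e'}\,\hat y\bigr),
$$
where $e$ and $e'$ are $O(L^{-\eta})$. They vanish for the flow $u$.

\noindent
Suppose first that $\sigma$ is small enough in terms of $q$. Let $\psi$ be the sheet which realizes $\sigma$, and let $S$ be the function of the pair $(\psi\hat x,\hat y)$. For large $L$, the same sheet realizes $\sigma(z_n)$. The function $S$ of the corresponding pair is
$$r\mapsto q\bigl(S(n/q+e+r/q)+e-e'\bigr).$$
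With $J_n=[n/q,(n+1)/q]$, we deduce that
\begin{equation}\label{child}
2\sigma(z_n)\ge q\,\sup_{J_n}|S|-Cq\,(|e|+|e'|).
\end{equation}
By Lemma \ref{good}, $\sup_{J_n}|S|\ge cq^{-A}\sigma\ge cq^{-A}L^{-\eta/2}$, so the last term is negligible for large $L$. Hence $\sigma(z_n)\ge q|S(t)|/4$ for all $t\in J_n$. By (\ref{moment}), the mean of the $\sigma(z_n)^{-\beta}$ is at most $Cq^{-\beta}\sigma^{-\beta}$. This is at most $V_L(z)/2$ for large $q$.

\noindent
In the remaining case, $d(\hat z,Z)$ is bounded below in terms of $q$. The maps $g_{\log q}u_t$, $0\le t\le1$, form a compact family of homeomorphisms preserving $Z$. So $d(z_n,Z)$ is bounded below too, for large $L$. This defines $b$.
\end{demo}

\noindent
We fix $q$, $b$ and $L_*$, the same for all pairs of factors. For $L=Tq^{-n}\ge L_*$, iteration gives
\begin{equation}\label{iter}
q^{-n}\sum_{0\le j<q^n}V_L(h_{jL}z)\le2^{-n}V_T(z)+2b,
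\end{equation}
and the same bound for $u$.

\begin{lem}\label{avoid}
There is $\kappa_0>0$ such that, if $d_T(z)\ge T^{-\kappa_0}$ and $L=Tq^{-n}\in[L_*,T^{1/2}]$, then
$$\frac1T\int_0^TV_L(h_tz)\,dt\le C.$$
\end{lem}

\begin{demo}
For $0\le s\le L$, the point $g_{-\log T}h_sz$ is within $CT^{-\alpha}$ of $g_{-\log T}z$. If $\kappa_0$ is small, (\ref{sigma}) gives $V_T(h_sz)\le CT^{A\kappa_0}$. Moreover $q^n\ge T^{1/2}$, so that $2^{-n}\le T^{-c}$. Apply (\ref{iter}) to $h_sz$, and average over $s$.
\end{demo}

\subsection{A non-concentration property}

We now show that the shears of the two factors rarely agree, unless they are essentially linear with the same slope.

\begin{lem}\label{noncon}
There are $\delta_2,\gamma>0$ such that the following holds for large $L$. Let $z=(x_1,x_2)$ and $(x_1',x_2')$ be points of $\X_1\times\X_2$. Assume that the functions $\Delta_i$ of the pairs $(x_i,x_i')$ are defined and bounded by $\delta_2$ on $[0,L]$. For an interval $I\subset[0,L]$, put
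$$
N(I)=|I|\,\max\Bigl(\omega_1(I),\ \omega_2(I),\ \sup_I|\Delta_1-\Delta_2|\Bigr),\qquad N=N([0,L]).
$$
Then, for $r\ge1$, the set $E$ of those $t\in[0,L]$ where $|\int_0^t(\Delta_1-\Delta_2)|\le r$ satisfies
$$|E|\le C\,L\,V_L(z)\,(r/N)^\gamma.$$
\end{lem}

\begin{demo}
First note that
\begin{equation}\label{Nsub}
N(I)\ge c\,(|I|/L)^{A+1}N.
\end{equation}
This follows from Lemma \ref{shape}(a) if one of the $\omega_i([0,L])$ exceeds $N/4L$. Otherwise $|\Delta_1-\Delta_2|\ge N/2L$ everywhere. For $I=[t,t+|I|]$, write $V(I)=V_{|I|}(u_tz)$, and let $V_0=8b$.\\

\noindent
{\bf Claim:} {\em There are $K$ and $\delta_2$ such that, if $|I|\ge K$, $V(I)\le V_0$ and $N(I)\ge Kr$, then $I$ contains an interval of length $2|I|/K$ disjoint from $E$.}\\

\noindent
If not, take counterexamples with $K\to\infty$ and $\delta_2\to0$, and rescale $I$ to $[0,1]$. Along a subsequence, the points $g_{-\log|I|}u_tz$ converge in $X_1\times X_2$ to some $(x,y)$. Since $V(I)\le V_0$, this point is not in $Z$. Consider the functions
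$$s\mapsto\frac1{N(I)}\int_0^{t+|I|s}(\Delta_1-\Delta_2),\qquad 0\le s\le1.$$
They are $1$-Lipschitz, and bounded by $1/K$ on sets which become dense. So they tend to $0$ uniformly. By Lemma \ref{shape}(b), their derivatives converge uniformly, along a subsequence, to a function $c_0+c_1\lambda_x-c_2\lambda_y$, where $|c_i|=\lim|I|\,\omega_i(I)/N(I)$. This function must vanish. The definition of $N(I)$ then forces $\max(|c_1|,|c_2|)=1$. Evaluating at $0$ and $1$ gives $c_0=0$ and $c_1=c_2$. Thus $\lambda_x=\lambda_y$ on $[0,1]$, which contradicts Proposition \ref{rigid}. The claim is proved.

\noindent
Fix a power $Q$ of $q$ with $Q\ge\max(K,q^2)$. Let $I$ be a long interval with $N(I)\ge Kr$, and cut it into $Q$ equal intervals $J$. By (\ref{iter}) for $u$, the mean of the $V(J)$ is at most $V(I)/4+2b$. Consider the weight $U(I)=1+V(I)/(2QV_0)$. We have
$$
\frac1Q\sum_{J\cap E\ne\emptyset}U(J)\le\Bigl(1-\frac1{4Q+2}\Bigr)\,U(I).
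$$
Indeed, if $V(I)\le V_0$, one of the $J$ misses $E$ by the claim, and the left side is at most $1-1/Q+1/4Q$. If $V(I)>V_0$, the left side is at most $1+\frac12(U(I)-1)$, and $U(I)-1>1/2Q$.

\noindent
Start from $[0,L]$. By (\ref{Nsub}), we can repeat this subdivision $n$ times, as long as $cQ^{-n(A+1)}N\ge Kr$. Since $N\le L$, all the intervals used have length at least $L^{1/2}$. We obtain
$$|E|\le L\Bigl(1-\frac1{4Q+2}\Bigr)^nU([0,L]).$$
The largest allowed $n$ gives the lemma. If there is none, the lemma is trivial.
\end{demo}

\section{Horocyclic means, Proofs of Theorems \ref{main} and \ref{sharp}}\label{means}

We return to $k$ factors, and $V_L$ now denotes the sum of the functions $V_L$ of all the pairs. By (\ref{sigma}), for each $\kappa>0$ there is $c>0$ such that, for $L>1$,
\begin{equation}\label{markov}
d_L(z)\le L^{-\kappa}\quad\Longrightarrow\quad V_L(z)\ge cL^{c}.
\end{equation}
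Since $\Dis_T\le2$, Theorem \ref{main} amounts to the following statement:
$$
\mbox{there is $\kappa>0$ such that }\ \Dis_T(z)\le CT^{-\kappa}\ \mbox{ whenever }\ d_T(z)\ge T^{-\kappa}.\eqno(*)
$$
We prove it by induction on $k$. The case $k=1$ is Lemma \ref{single}. Let $k\ge2$, and assume $(*)$ for fewer factors, with exponent $2\kappa'$.

\noindent
Using partitions of unity at scale $\eps$, we can approximate any $\Phi$ with $\|\Phi\|\le1$, up to $O(\eps)$, by a sum of $O(\eps^{-3k})$ products of functions of one variable of norm $O(1/\eps)$. So it is enough to bound the means of products by a negative power of $T$. By the induction hypothesis, we may subtract from each factor its integral. We therefore fix
$$\Phi=\varphi_1\otimes\dots\otimes\varphi_k,\qquad\|\varphi_i\|\le1,\qquad m_i(\varphi_i)=0.$$

\subsection{Correlated times}\label{corr}

We shall choose a small exponent $\gamma_0\in(0,1)$, and then large numbers $B$, $B'$, $J$, $B''$, in this order. The exponents $A$ and $\alpha$ below do not depend on these choices. Let $T$ be large, and let $R$ be the largest power of $q$ not exceeding $T^{1/B''}$. Take $W$ and $L_0$ of the form $Tq^{-n}$, within a factor $q$ of $R^B$ and $R^{B'}$ respectively. Put
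$$
\eps=R^{-\gamma_0},\qquad L_j=R^jL_0\quad(0\le j\le J).
$$
We take $B''$ so large that $L_J\le T^{1/2}$. We assume that
\begin{equation}\label{absurd}
d_T(z)\ge T^{-\kappa_0}\qquad\mbox{and}\qquad\left|\frac1T\int_0^T\Phi(h_tz)\,dt\right|\ge8\eps,
\end{equation}
and we look for a contradiction. This will prove $(*)$.

\noindent
Let $\mathcal B$ be the set of points $y\in Y$ such that
$$
\left|\frac1W\int_0^W\Phi(h_sy)\,ds\right|\ge\eps\qquad\mbox{and}\qquad\Dis_W(y_2,\dots,y_k)\le W^{-\kappa'},
$$
and let $E=\{t\in[0,T]:h_tz\in\mathcal B\}$. By (\ref{absurd}), the first condition holds at $h_tz$ for a set of times of measure at least $6\eps T$. By the induction hypothesis, (\ref{markov}) and Lemma \ref{avoid}, the second one fails on a set of measure at most $CW^{-c}T$. This is less than $\eps T$ if $B$ is large. Hence $|E|\ge5\eps T$.

\noindent
Let $G$ be the set of times $p\in E$ such that, for $1\le j\le J$,
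\begin{equation}\label{G}
|E\cap[p,p+L_j]|\ge\eps L_j/J\qquad\mbox{and}\qquad V_{L_j}(h_pz)\le\eps^{-2}.
\end{equation}
Fix $j$. In any interval of length $L_j$, the points of $E$ where the first condition fails have measure at most $\eps L_j/J$, as one sees by considering their infimum. By Lemma \ref{avoid}, the second condition fails on a set of measure at most $C\eps^2T$. Summing over $j$, we get $|G|\ge\eps T$.

\subsection{Clusters}

An {\em $L$-cluster} is a set $P\subset G$ of positive measure, together with measurably chosen lifts $z^p=(x_1^p,\dots,x_k^p)$ of the points $h_pz$, $p\in P$, with the following property. For all $p,p'\in P$ and all $i$, the functions of the pair $(x_i^p,x_i^{p'})$ satisfy
\begin{equation}\label{cluster}
|\tau(0)|\le1\qquad\mbox{and}\qquad|\Delta|\le1/L\ \mbox{ on }[-L,L].
\end{equation}
We denote these functions by $\tau_i^{p,p'}$, $\Delta_i^{p,p'}$ and $\theta_i^{p,p'}$. The first coordinate alone forces clusters to be small.

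\begin{lem}\label{small}
If $B''$ is large enough, every $L_J$-cluster $P$ satisfies $|P|\le CT/L_J^2$.
\end{lem}

\begin{demo}
Write $L=L_J$, and fix $p\in P$. For $K=1,2$, let $\mathcal U_K$ be the set of $x'\in\X_1$ such that the pair $(x_1^p,x')$ satisfies $|\tau(0)|\le K$, and $|\Delta|\le K/L$ on $[-L,L]$. The set $\mathcal U_2$ is a union of horocyclic arcs of bounded length.

\noindent
The map $g_{-\log L}$ multiplies the transverse measure $\mu^0$ of these horocycles by $L$. By Lemma \ref{shape}(c), their images cross the weak stable leaf of $g_{-\log L}x_1^p$ inside a rectangle, of bounded width in the stable direction and of width $4/L$ in the flow direction. This rectangle has measure $O(1/L)$. So the projection of $\mathcal U_2$ to $X_1$ has $m_1$-measure $O(L^{-2})$.

\noindent
By Lemma \ref{shape} and (\ref{cocycle}), $\mathcal U_2$ contains the $L^{-A}$-neighborhood of $\mathcal U_1$. Apply Lemma \ref{single} to a function of norm $O(L^A)$ lying between the indicator functions of the two projections. We get $|P|\le CT(L^{-2}+L^AT^{-\eta})$.
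\end{demo}

\noindent
The next lemma is the heart of the proof. When the scale is multiplied by $R$, a cluster loses little more than a factor $R$, which accounts for a common linear shear of all the factors.

\begin{lem}\label{step}
With a suitable choice of $\gamma_0$, $B$ and $B'$, independent of $J$, the following holds for large $T$. For $1\le j\le J$, every $L_{j-1}$-cluster $P$ contains an $L_j$-cluster $P'$ with $|P'|\ge R^{-3/2}|P|$.
\end{lem}

\begin{demo}
Write $L=L_j$. By Lemma \ref{shape}(a), all the functions $\Delta_i^{p,p'}$ are defined on $[-10L,10L]$, and bounded there by $\delta=R^A/L$. By Lemma \ref{shear}, for $|t|\le5L$ we have
$$|\tau_i^{p,p'}(t)-t|\le H\qquad\mbox{and}\qquad|\theta_i^{p,p'}(t)-t|\le H,\qquad\mbox{where }H=CR^A.$$
We take $B$ so large that $H^AW^{-\alpha\kappa'}\le\eps^3$. We then take $B'$ so large that $(W+H)^A\delta^\alpha\le\eps^3$, $\delta H\le1$, and $\delta L^{1-\eta}+\delta^2L\le1$. In particular, (\ref{theta}) becomes
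\begin{equation}\label{theta2}
\theta_i^{p,p'}(t)=t+\int_0^t\Delta_i^{p,p'}+O(1)\qquad(|t|\le5L).
\end{equation}
Fix $p_0\in P$, and write $\theta^p_i=\theta_i^{p_0,p}$. For $t\in[0,L]$, put
$$
a_i^p(t)=\theta_1^p(t)-\theta_i^p(t),\qquad P_t=\{p\in P:\ h_{\theta_1^p(t)}z^p\in\mathcal B\},
$$
and consider the vector $a^p(t)=(a_2^p(t),\dots,a_k^p(t))$, with the supremum norm. The map $\theta_1^p$ has derivative at most $2$, and $\theta_1^p([0,L])$ contains $[H,L-H]$. By (\ref{G}), each $p\in P$ belongs to $P_t$ for a set of $t$ of measure at least $\eps L/4J$. Hence
\begin{equation}\label{mass}
\frac1L\int_0^L|P_t|\,dt\ge\frac{\eps}{4J}\,|P|.
\end{equation}

\noindent
{\bf 1-} {\em Let $r=\eps^{-3/\eta}$. For each $t$, the vectors $a^p(t)$, $p\in P_t$, are covered by at most $8\eps^{-2}$ balls of radius $r$.}

\noindent
We omit $t$ from the notation, and put $y_i=h_tx_i^{p_0}$. The $i$-th coordinate of $h_{\theta_1^p}z^p$ is $h_{a_i^p}y_i^p$, where $y_i^p=h_{\theta_i^p}x_i^p$ is within $C\delta$ of $y_i$. By (\ref{growth}), replacing $y_i^p$ by $y_i$ changes the values of $\varphi_i$ by $O(\eps^3)$, up to time $W+2H$. Consider the functions
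$$
F_0(s)=\varphi_1(h_sy_1),\qquad F^p(s)=\prod_{i\ge2}\varphi_i(h_{s+a_i^p}\,y_i),
$$
in $L^2([0,W],ds/W)$. They have norm at most $1$. For $p\in P_t$, the first condition in the definition of $\mathcal B$ gives $|\langle F_0,F^p\rangle|\ge\eps/2$.

\noindent
Let $p,p'\in P_t$. Up to $O(\eps^3)$, the product $\langle F^p,F^{p'}\rangle$ is the mean of the function
$$\bigotimes_{i\ge2}\ \varphi_i\cdot\bigl(\varphi_i\circ h_{a_i^{p'}-a_i^p}\bigr)$$
on the orbit of length $W$ of the point $(h_{a_i^p}y_i^p)_{i\ge2}$. By (\ref{growth}), this function has H\"older norm $O(H^A)$. By the second condition in the definition of $\mathcal B$, its mean equals its integral up to $O(\eps^3)$. If $|a^p-a^{p'}|\ge r$, this integral is $O(\eps^3)$, by the mixing estimate of Lemma \ref{single}.

\noindent
Now take $n$ elements of $P_t$ whose vectors are $r$-separated. With suitable signs,
$$
\frac{n^2\eps^2}4\le\Bigl\langle F_0,\sum\pm F^p\Bigr\rangle^2\le\Bigl\|\sum\pm F^p\Bigr\|_{L^2}^2\le n+Cn^2\eps^3.
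$$
So $n\le8\eps^{-2}$. A maximal separated family gives the covering.\\

\noindent
{\bf 2-} {\em There are $p_1\in P$ and $P_1\subset P$, with $|P_1|\ge\eps^5|P|$, such that for all $p\in P_1$}
\begin{equation}\label{often}
|\{t\in[0,L]:\ |a^p(t)-a^{p_1}(t)|\le2r\}|\ge\eps^5L.
\end{equation}
By the first step and the Cauchy-Schwarz inequality, the pairs $(p,p')\in P_t^2$ with $|a^p(t)-a^{p'}(t)|\le2r$ have measure at least $\eps^2|P_t|^2/8$. Integrate over $t$ and use (\ref{mass}). The triples $(p,p',t)$ which satisfy this inequality have measure at least $c\,\eps^4J^{-2}|P|^2L$. This exceeds $2\eps^5|P|^2L$ for large $T$, and Fubini's theorem provides $p_1$ and $P_1$.\\

\noindent
{\bf 3-} {\em Construction of $P'$.} Let $p\in P_1$, and write $\Delta_i=\Delta_i^{p_1,p}$. Put $t_i=\theta_i^{p_1}(t)$, so that $|t_i-t|\le H$. By (\ref{cocycle}) and (\ref{theta2}),
$$
\theta_i^p(t)-\theta_i^{p_1}(t)=\theta_i^{p_1,p}(t_i)-t_i=\int_0^t\Delta_i+O(1).
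$$
Therefore
$$a_i^p(t)-a_i^{p_1}(t)=\int_0^t(\Delta_1-\Delta_i)+O(1).$$
By (\ref{often}), this integral is bounded by $3r$ on a set of measure at least $\eps^5L$. Apply Lemma \ref{noncon} to the factors $1$ and $i$, at the point $z^{p_1}$. By (\ref{G}), it gives $\eps^5\le C\eps^{-2}(3r/N)^\gamma$. Thus $N\le C\eps^{-A_1}$, where $A_1=3/\eta+7/\gamma$.

\noindent
By Lemma \ref{shape}(a), it follows that $L\,|\Delta_i-\Delta_1(0)|\le C\eps^{-A_1}$ on $[-2L,2L]$, for all $i$. Moreover $L\,|\Delta_1(0)|\le R$, because $P$ is an $L_{j-1}$-cluster. So the point
$$
\bigl(L\,\Delta_i^{p_1,p}(-2L),\ L\,\Delta_i^{p_1,p}(2L)\bigr)_{1\le i\le k}\in\R^{2k}
$$
lies within $C\eps^{-A_1}$ of the segment $\{(s,\dots,s):|s|\le R\}$. This neighborhood is covered by $CR\,\eps^{-2kA_1}$ unit cubes. Let $P'$ be the set of $p\in P_1$ whose points lie in the cube that receives the largest measure. With $\gamma_0=1/(20+8kA_1)$, we have
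$$|P'|\ge c\,\eps^{5+2kA_1}R^{-1}|P|=cR^{-5/4}|P|\ge R^{-3/2}|P|.$$
Finally, let $p,p'\in P'$. By (\ref{cocycle}), $|\Delta_i^{p,p'}|\le1/L$ at the two points $\tau_i^{p_1,p}(\pm2L)$, which lie on either side of $[-L,L]$. Since $\Delta_i^{p,p'}$ is monotone, the same bound holds on $[-L,L]$. So $P'$ is an $L$-cluster.
\end{demo}

\subsection{Proof of Theorems \ref{main} and \ref{sharp}}

\begin{demon}{of Theorem \ref{main}}
By Lemma \ref{shape}, the times $p\in G$ for which $h_pz$ lies in a given ball of radius $L_0^{-A}$ satisfy (\ref{cluster}) with $L=L_0$. Cover $Y$ by such balls. Since $|G|\ge\eps T$, we obtain an $L_0$-cluster of measure at least $L_0^{-A}T$, for a larger $A$. Apply Lemma \ref{step} $J$ times, and then Lemma \ref{small}. We get
$$
L_0^{-A}\,R^{-3J/2}\,T\le C\,L_0^{-2}\,R^{-2J}\,T.
$$
Choose $J>2AB'+2$, and then $B''$ as required above. The inequality is false for large $T$. Hence (\ref{absurd}) cannot hold, and $(*)$ is proved for $k$ factors.
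\end{demon}

\begin{demon}{of Theorem \ref{sharp}}
Let $c_0>0$ be a small constant. For a pair $i<j$, put $\sigma=\sigma(g_{-\log T}(x_i,x_j))$. Suppose that $\sigma<c_0R/T$. Then there is a sheet $\psi$ such that the pair $(\psi x_i,x_j)$ satisfies $|S|\le2c_0R$ and $|\Delta|\le c_0R/T$ on $[0,T]$. By Lemma \ref{shape}, the second alternative holds, with $y=\psi x_i$ and $a=S$.

\noindent
Assume now that $\sigma\ge c_0R/T$ for every pair. We may also assume that $R$ is large. Fix a pair, and let $q_1$ be the largest power of $q$ with $q_1\sigma\le\delta_1/3$. If there is none, put $q_1=1$. Then $T/q_1\ge c_0R$, and we claim that the function $V$ of this pair satisfies
$$
\frac1{q_1}\sum_{0\le n<q_1}V_{T/q_1}(u_{nT/q_1}z)\le C(q_1\sigma)^{-\beta}\le C.
$$
This is clear if $q_1=1$. Otherwise, repeat the computation of Lemma \ref{drift}, with $q_1$ in place of $q$ and $e=e'=0$. The points $z_n$ satisfy $\varrho\le3q_1\sigma\le\delta_1$ for the sheet which realizes $\sigma$. So (\ref{child}) holds, and (\ref{moment}) gives the claim.

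\noindent
Choose $L=Tq^{-n}$ with $c_0R/q<L\le c_0R$. By the claim and (\ref{iter}), applied to each pair, the mean of $V_L$ over the points $u_{lL}z$, $0\le l<T/L$, is bounded. By $(*)$ and (\ref{markov}), all these points, except for a proportion $O(L^{-c})$, satisfy $\Dis_L\le CL^{-\kappa}$. Since $\Dis_T(z)$ is at most the mean of the $\Dis_L(u_{lL}z)$, the first alternative holds.
\end{demon}

\section{Application to joinings and to mixing}\label{appl}

Let $Z_{ij}^u$ be the set of pairs $(x,y)$ such that $(x,u_ay)\in Z_{ij}$ for some $a\in\R$. It is a Borel set, invariant under $h$. By the first step in the proof of Proposition \ref{rigid}, the number $a$ is unique.

\begin{lem}\label{int}
Let $\rho$ be an ergodic $h$-invariant probability on $X_i\times X_j$, with $\rho(Z^u_{ij})=0$. Then $\int V_L\,d\rho\le C$ for every large power $L$ of $q$.
\end{lem}

\begin{demo}
Take a point $z=(x,y)\notin Z_{ij}^u$ which satisfies Birkhoff's theorem for all these functions $V_L$. Suppose that $d(g_{-s}z,Z_{ij})\to0$ as $s\to+\infty$. The sheets being separated, we would have $d(g_{-s}\psi x,g_{-s}y)\to0$ for a single sheet $\psi$. Then $y\in H^+(\psi x)$, which is excluded. Since $Z_{ij}$ is compact and $g$-invariant, $d_T(z)$ is therefore bounded below along a sequence of powers $T$ of $q$. Lemma \ref{avoid} applies along this sequence.
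\end{demo}

\subsection{Proof of Theorem \ref{joinings}}

\begin{demon}{of Theorem \ref{joinings}}
Write $i\sim j$ if $i=j$, or if $(x_i,x_j)\in Z^u_{ij}$ almost surely. By ergodicity, this event has probability $0$ or $1$. By Proposition \ref{rigid} and (\ref{cov}), $\sim$ is an equivalence relation. Its classes will be the blocks.

\noindent
Suppose first that all the classes are singletons. By Lemma \ref{int}, (\ref{markov}) and $(*)$, the integral $\int\Dis_L\,d\rho$ tends to $0$ along the powers of $q$. Since $\rho$ is invariant, $|\rho(\Phi)-m(\Phi)|\le\|\Phi\|\int\Dis_L\,d\rho$. Hence $\rho=m$.

\noindent
In general, let $b$ be a class, with least element $i$. For $j\in b\setminus\{i\}$, let $y_j$ be the point of the horocycle of $x_j$ with $(x_i,y_j)\in Z_{ij}$, and put $y_i=x_i$. The point $y_b=(y_j)_{j\in b}$ lies in the fiber product of the $Z_{ij}$ over $X_i$, which is a finite cover of $X_i$. The map $z\mapsto y_b$ carries $h$ to the lift of $h^i$. By ergodicity, $y_b$ lies almost surely in one component of this cover. Such a component is the image of $\X_i$ by a family of sheets $g_{s_j}\circ d\iota_j$. It is therefore identified with $T^1N_b$, where
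$$N_b=\Bigl(\bigcap_{j\in b}\iota_j^{-1}\Gamma_j\,\iota_j\Bigr)\backslash\M_i ,$$
and the $\iota_j$ induce the coverings $\pi_j$.

\noindent
The surfaces $N_b$ satisfy our assumptions. The image of $\rho$ on $\prod_bT^1N_b$ is ergodic. No two of its factors are equivalent, because $y_b$ has the same profile as $x_i$. By the first case, the points $y_b$ are independent, and each is distributed according to the invariant probability of its flow.

\noindent
Finally, write $x_j=h^j_{a_j}y_j$. Along the flow, $a_j$ changes by a cocycle which depends only on $y_b$. The conditional law of $a_j$ given $y_b$ is translated by the same cocycle. So the difference between $a_j$ and the smallest median of this law is invariant, hence constant. This shows that $a_j$ is a measurable function of $y_b$.
\end{demon}

\subsection{Proof of Theorem \ref{mixing}}

\begin{demon}{of Theorem \ref{mixing}}
We apply Theorem \ref{main} to $k$ copies of the flow, and write $Z$ for the common set $Z_{ij}$. We may assume that $D=\min|t_i-t_j|$ is large. Put $z(x)=(h_{t_1}x,\dots,h_{t_k}x)$. By invariance of $m$, for any $T\ge1$, the quantity to be estimated is at most
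$$
C\int_X\Dis_T(z(x))\,dm(x)\le CT^{-\kappa/2}+C\sum_{i<j}\int_X\chi(x,h_{t_j-t_i}x)\,dm(x),
$$
where
$$\chi(x,y)=\max\bigl(0,\ 2-T^{\kappa/2}\,d(g_{-\log T}(x,y),Z)\bigr).$$
We have $\|\chi\|\le CT^A$. Approximate $\chi$ by a sum of products, as in section \ref{means}, and use Lemma \ref{single}. Each integral on the right is then
$$\int\chi\,d(m\times m)+O(T^AD^{-c}).$$
The measure $m\times m$ is ergodic, because $h$ is mixing. It gives no mass to $Z^u$, whose fibers are finite unions of horocycles. If $T$ is a large power of $q$, Lemma \ref{int} and (\ref{markov}) thus give $\int\chi\,d(m\times m)\le CT^{-c}$. We conclude by taking $T$ comparable to a small positive power of $D$.
\end{demon}

\end{document}
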